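\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ran}{\mathbb{R}_{\mathrm{an}}}
\newcommand{\Ranexp}{\mathbb{R}_{\mathrm{an},\exp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Hardt's conjecture on prox-regular sets]{Switch points of geodesics and Hardt's conjecture on prox-regular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a compact real analytic Riemannian manifold with boundary or corners, the number of times a geodesic changes stratum is bounded in terms of its length alone. It follows that the intrinsic distance is subanalytic, as Hardt conjectured for all compact subanalytic sets. We then show that the general conjecture is false, already for a semialgebraic prox-regular subset of $\RR^3$ which is a manifold with corners away from one point.
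\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec1}

On a compact real analytic Riemannian manifold without boundary, all shortest paths are given by one analytic map, the exponential map. For this reason the distance function is subanalytic and the cut locus of a point can be triangulated; see Tamm \cite{Tamm} and Buchner \cite{Buchner}. Hardt \cite{Hardt} conjectured that the intrinsic distance of every compact connected subanalytic set is subanalytic. Kurdyka and Orro \cite{KO} proved that for each $\eps>0$ it lies within a factor $1+\eps$ of a subanalytic distance. The intrinsic geometry near singular points was studied further by Bernig and Lytchak \cite{BL} and, for horns, by Grandjean and Grieser \cite{GG}.

A difficulty appears as soon as the manifold has a boundary, that is, in the presence of an obstacle. Geodesics are then only of class $C^{1,1}$, and they branch, since a geodesic running along the obstacle may leave it tangentially; see \cite{ABB,MS}. The points at which a geodesic passes between the boundary and the interior are called switch points, and for a $C^\infty$ obstacle they may accumulate. Albrecht and Berg \cite{AB} proved that they do not accumulate for one analytic obstacle in Euclidean space. Yang \cite{Yang} continued this work in $\RR^3$, with one or two obstacles. To describe the distance function, however, one needs a bound which is uniform over all geodesics of a given length. As far as we know, such a bound has not been available in general, even for one obstacle in $\RR^n$.

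Manifolds with boundary or corners are examples of prox-regular sets. Geodesics on such sets were studied by Canino \cite{Canino} in Euclidean space and by Ferrera, Pouryayevali and Radmanesh \cite{FPR} in Riemannian manifolds. The idea of \cite{FPR} is to vary a curve freely and to bring it back to the set $S$ by the metric projection, whose local Lipschitz constant is $1+O(\dist(\cdot,S))$. This gives a bound for the acceleration and the inclusion
\begin{equation}\label{incl}
D_t\dot\gamma(t)\in N^P_S(\gamma(t))\quad\text{for a.e. } t,
\end{equation}
where $N^P_S$ is the proximal normal cone. What matters for us is that \eqref{incl} is obtained with no knowledge of the set of contact times, so it can be used to study that set.

The purpose of this paper is to settle the uniformity problem and Hardt's conjecture. We consider the sets which are convex polyhedral cones in suitable analytic charts. They include analytic manifolds with boundary or corners, in any dimension and with any analytic metric. We prove that in a compact part of such a set, a solution of \eqref{incl} of length $l$ has at most $N(1+l)$ switch points (Theorem \ref{main1}). We deduce that the intrinsic distance is subanalytic (Theorem \ref{main2}) and that cut loci can be triangulated. On the other hand, Hardt's conjecture fails if a circular cone is allowed in place of a polyhedral one at a single point. The intrinsic distance of a semialgebraic prox-regular set need not even be definable in $\Ranexp$ (Theorem \ref{main3}). We do not decide whether it is always definable in some o-minimal structure.

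To prove the bound, we observe a geodesic from a fixed time on a logarithmic scale. Outside a bounded number of scales, the force which presses it against the obstacle is close to a monomial. There \eqref{incl} becomes a damped equation with finitely many equilibria, and near each equilibrium either a constraint or a dimension can be discarded. The use of Noetherianity to bound switchings, and of such bounds to obtain subanalyticity, is familiar in control theory; see Sussmann \cite{Sussmann}. The energy of the damped equation plays the role of Weiss's monotonicity formula \cite{Weiss}.

Section \ref{sec2} fixes the notation and lists the results that we quote. In Section \ref{sec3} we derive \eqref{incl} by the method of \cite{FPR} and study its solutions at small scales. Section \ref{sec4} contains the main theorems.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
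\section{Preliminaries and notations}\label{sec2}

In what follows, $(M,g)$ is a real analytic manifold with a real analytic Riemannian metric, $d$ is its distance, and $S\subset M$ is closed. The intrinsic distance $d^S(x,y)$ is the infimum of the lengths of curves in $S$ from $x$ to $y$. In a chart we regard $g(x)$ as a matrix. We write $v\cdot w$ and $|v|$ for the Euclidean product and norm, and $\Pi_L$ for the Euclidean orthogonal projection onto a subspace $L$. Constants denoted by $C$ may change from line to line.

A vector $v\in T_xM$ belongs to $N^P_S(x)$ if, for some $\sigma>0$,
\begin{equation}\label{prox}
\langle v,\exp_x^{-1}y\rangle\le\sigma\|v\|\,d^2(x,y)
\end{equation}
for all $y\in S$ near $x$. The set $S$ is prox-regular if each of its points has a neighborhood in which \eqref{prox} holds, with one constant $\sigma$, for all $x,y\in S$ and $v\in N^P_S(x)$. In a chart, $\exp_x^{-1}y=y-x+O(|y-x|^2)$. Hence $v\in N_S^P(x)$ if and only if $g(x)v$ is a Euclidean proximal normal, and prox-regularity may be tested in any chart with the Euclidean metric.

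We use the following consequence of \cite[Theorem 3.5]{FPR}, whose Euclidean case is due to Federer \cite{Federer}. Each point of a prox-regular set $S$ has a neighborhood in $M$ on which the metric projection $P_S$ is single-valued and Lipschitz, and on which
\begin{equation}\label{lip}
\limsup_{y\to x}\frac{d(P_S(x),P_S(y))}{d(x,y)}\le1+C\dist(x,S).
\end{equation}

Let $\ell_1,\dots,\ell_k$ be linear forms on $\RR^n$, which we identify with vectors. They may be dependent, and some may vanish. For a point $x$ of the cone $K=\{\ell_1\ge0,\dots,\ell_k\ge0\}$ put
\[
\mathcal I(x)=\{i:\ell_i(x)=0\},\qquad L(x)=\bigcap_{i\in\mathcal I(x)}\ker\ell_i .
\]
The tangent cone is $T_K(x)=\{v:\ell_i(v)\ge0\text{ for } i\in\mathcal I(x)\}$. Its polar, the normal cone $N_K(x)$, is generated by the vectors $-\ell_i$ with $i\in\mathcal I(x)$. Thus $N_K(x)\perp L(x)$, and $N_K(y)\subset N_K(x)$ for $y\in K$ near $x$. The derivative of an absolutely continuous function vanishes almost everywhere on the zero set of the function. Applying this twice, we see that a curve $x$ of class $W^{2,1}$ in $K$ satisfies
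\begin{equation}\label{tang}
x(t),\ \dot x(t),\ \ddot x(t)\in L(x(t))\quad\text{for a.e. } t.
\end{equation}

We call $S$ \emph{locally polyhedral at $x\in S$} if, in some analytic chart centered at $x$, it coincides with such a cone $K$. We always normalize the chart so that $g(0)$ is the identity matrix. We call $S$ \emph{locally polyhedral} if this holds at all its points. Such a set is prox-regular, since it is convex in charts. Examples are analytic submanifolds with boundary or corners, and sets $\{f_1\ge0,\dots,f_k\ge0\}$ where the $f_i$ are analytic and, at each point, those which vanish have independent differentials.

The $m$th \emph{stratum} of a locally polyhedral set consists of the points at which the largest subspace of the tangent cone has dimension $m$. In a chart this subspace is $L(x)$. Near $x$, the stratum of $x$ coincides with $L(x)$ and also with $\{y\in K:\mathcal I(y)=\mathcal I(x)\}$. So the strata are analytic submanifolds. A time $t$ is a \emph{switch time} of a curve $\gamma$ in $S$ if no neighborhood of $t$ is mapped into a single stratum. Equivalently, $\mathcal I(\gamma(\cdot))$ is not constant near $t$. In particular, isolated contacts with the boundary are counted.

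For subanalytic sets and o-minimal structures we refer to \cite{BM,DM}. A function is subanalytic if its graph is. A bounded subset of $\RR^m$ is subanalytic if and only if it is definable in the structure $\Ran$. Definable sets are stable under Boolean operations, products and projections, hence under all first order definitions. Through finitely many charts, this applies to relatively compact subanalytic subsets of manifolds. Adjoining the exponential function to $\Ran$ gives the structure $\Ranexp$. We need three further facts.
\begin{itemize}
\item[(F1)] A compact subanalytic set is homeomorphic to a finite simplicial complex \cite{DM}.
\item[(F2)] A function on $(0,\eps)$ which is definable in $\Ran$ either vanishes near $0$ or is asymptotic to $cu^\lambda$ as $u\to0^+$, with $c\neq0$ and $\lambda\in\mathbb Q$ \cite{DM}.
\item[(F3)] If a function on $(0,\eps)$ is definable in $\Ranexp$ and has an asymptotic expansion $\sum_{m\ge0}a_mu^m$ as $u\to0^+$, then this series has positive radius of convergence \cite[Section 5]{DMM}.
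\end{itemize}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Weak geodesics at small scales}\label{sec3}

We begin with the notion of geodesic introduced in \cite{FPR}.

\begin{definition}
Let $J$ be a compact interval. A curve $\gamma\in W^{2,2}(J,M)$ with values in $S$ is a weak geodesic on $S$ if it satisfies \eqref{incl}.
\end{definition}

In a chart in which $S$ is a cone $K$, the inclusion \eqref{incl} says that
\begin{equation}\label{EL}
\nu:=\frac{d}{dt}\big(g(x)\dot x\big)-\frac12\nabla_x\big(g(x)\dot x\cdot\dot x\big)\in N_K(x)\quad\text{a.e.}
\end{equation}
We also write this as
\begin{equation}\label{EL2}
g(x)\ddot x=\Theta(x,\dot x)+\nu,
\end{equation}
where $\Theta$ is analytic. By \eqref{tang}, $\nu\cdot\dot x=\nu\cdot\ddot x=0$ a.e. Hence a weak geodesic has constant speed and belongs to $W^{2,\infty}$. The following two reductions will be used in an induction.
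\begin{itemize}
\item[(R1)] If $\ell_i(x)>0$ on $J$, then $x$ is a weak geodesic on the cone defined by the other $k-1$ forms.
\item[(R2)] If $x$ lies in a linear subspace $H$, then it is a weak geodesic on the cone $K\cap H$, for the restrictions of $g$ and of the $\ell_i$ to $H$. This follows by applying $\Pi_H$ to \eqref{EL}.
\end{itemize}
Neither reduction changes the sets $\mathcal I(x(t))$. By (R2), on an interval where $\mathcal I(x(t))$ is constant, $x$ is an ordinary geodesic of the subspace $L(x(t))$ with the metric induced by $g$.

The next statement is a special case of the results of \cite{FPR}. We include the proof, which is short in our setting.

\begin{proposition}\label{short}
A unit speed shortest path in a locally polyhedral set is a weak geodesic.
\end{proposition}

\begin{proof}
The assertion is local, so let $x:J\to K$ lie in a chart in which \eqref{lip} holds. This curve minimizes the energy $E(x)=\frac12\int_Jg(x)\dot x\cdot\dot x\,dt$ among Lipschitz curves in $S$ with the same end points. Let $V$ be smooth with compact support in the interior of $J$, and put $x_s=x+sV$. For small $s>0$, \eqref{lip} gives
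\[
E(x)\le E(P_S\circ x_s)\le E(x_s)+C\int_J\dist(x+sV,K)\,dt,
\]
where the last distance is Euclidean and $C$ does not depend on $V$. The quotient $\dist(x+sV,K)/s$ is at most $|V|$ and tends to $\dist(V,T_K(x))$ as $s\to0^+$. Therefore the distribution $\nu$ defined in \eqref{EL} satisfies
\begin{equation}\label{var}
\langle\nu,V\rangle=-\frac{d}{ds}\Big|_{s=0}E(x_s)\le C\int_J\dist\big(V,T_K(x)\big)\,dt\le C\|V\|_{L^1}.
\end{equation}
Hence $\nu\in L^\infty$, so $g(x)\dot x$ is Lipschitz and $x\in W^{2,\infty}$. Now take $V=\psi v$ in \eqref{var}, with $\psi\ge0$ and with $v$ in a countable dense subset of $\RR^n$. It follows that, for a.e.\ $t$, we have $\nu(t)\cdot v\le C\dist(v,T_K(x(t)))$ for all $v$. Thus $\nu(t)\in N_K(x(t))$.
\end{proof}

Analyticity enters the bound on switch times only through the following standard lemma.

\begin{lemma}\label{noether}
Let $X$ be an analytic vector field on an open set $\Omega\subset\RR^m$, let $f:\Omega\to\RR^n$ be analytic, and let $\Omega_0\subset\Omega$ be compact. There are an integer $D_0\ge0$ and a constant $C$ with the following property. If $w:[0,T]\to\Omega_0$ is an integral curve of $X$ with $T\le1$, and $\mu_i$ are the Taylor coefficients of $\mu=f\circ w$ at $0$, then
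\[
\Big|\mu(t)-\sum_{i=0}^{D_0}\mu_it^i\Big|\le Ct^{D_0+1}\max_{i\le D_0}|\mu_i|\qquad(0\le t\le T).
\]
\end{lemma}

\begin{proof}
The ring of analytic germs at a point is Noetherian. So each point of $\Omega_0$ has a neighborhood on which $X^{j+1}f=\sum_{i\le j}A_iX^if$ for some $j$ and some analytic matrices $A_i$. Applying $X$, we get such a relation for every larger $j$, on the same neighborhood. By compactness, there is $D_0$ such that $|X^{D_0+1}f|\le C\sum_{i\le D_0}|X^if|$ on $\Omega_0$. Thus $|\mu^{(D_0+1)}|\le C\sum_{i\le D_0}|\mu^{(i)}|$. By Gronwall's inequality, both sides are at most $C\max_{i\le D_0}|\mu_i|$ on $[0,T]$, and Taylor's formula completes the proof.
\end{proof}

We next study the damped inclusion which will arise from \eqref{EL} by rescaling. It is essential that the constants below do not depend on the length of $J$.

\begin{lemma}\label{model}
Let $W$ be a Euclidean space and let $K'=\{\ell_1\ge0,\dots,\ell_k\ge0\}\subset W$, where $\bigcap_i\ker\ell_i=\{0\}$. Let $a\ge3$, $b>0$, $\Lambda>0$, and let $p\in W$ be a unit vector. Then there are $\eps>0$ and $A\in\mathbb N$ with the following property. Suppose that $J$ is a compact interval and that $z\in W^{2,\infty}(J,W)$ takes values in $K'$ and satisfies, almost everywhere, $|z|,|z'|,|z''|\le\Lambda$ and
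\begin{equation}\label{damped}
z''+az'+bz=p+\zeta+\nu,\qquad\nu\in N_{K'}(z),\quad|\zeta|\le\eps .
\end{equation}
Then $J$ is a union of at most $A$ closed intervals, each of one of three kinds: its length is at most $1$; some $\ell_i(z)$ is positive on it; or $p\cdot z$ vanishes identically on it.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the finite family of subspaces $L(x)$, $x\in K'$, and put
\[
Z=\{b^{-1}\Pi_Lp:L\in\mathcal L\}.
\]

\emph{Step 1.} We claim that for each $\delta>0$ there is $\eta(\delta)>0$ such that the following holds. If $\int|z'|^2\le\eta(\delta)$ and $|\zeta|^2\le\eta(\delta)$ on an interval of length $1$, then there is $z_0\in Z$ such that $|z-z_0|+|z'|\le\delta$ on that interval.

Otherwise there are solutions $z_m$ on $[0,1]$ which violate the conclusion, while $\int|z_m'|^2\to0$ and $\|\zeta_m\|_{L^\infty}\to0$. By the bound $\Lambda$, a subsequence converges in $C^1$ to a constant $z_0\in K'$. Put $L=L(z_0)$. For large $m$ we have $\nu_m\in N_{K'}(z_0)\subset L^\perp$. Apply $\Pi_L$ to \eqref{damped}, integrate over $[0,1]$ and pass to the limit. This gives $bz_0=\Pi_Lp$, so $z_0\in Z$, a contradiction.

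\emph{Step 2.} We choose the constants. Let $c$ be the least nonzero value of $|\Pi_Lp|$ for $L\in\mathcal L$, with $c=1$ if there is none. Fix $\delta>0$ so small that
\begin{itemize}
\item[(i)] distinct points of $Z$ are more than $2\delta$ apart;
\item[(ii)] for each $z_0\in Z\setminus\{0\}$, some $\ell_i$ has no zero in $\overline B(z_0,\delta)$;
\item[(iii)] $(a+b)\delta\le c^2/4$.
\end{itemize}
Put $\eta_1=\eta(\delta)$ and
\[
\mathcal E(z,v)=\tfrac12|v|^2+\tfrac b2|z|^2-p\cdot z .
\]
Let $G\subset\RR$ be the union of the closed intervals of radius $\eta_1/(4\,\#Z)$ centered at the numbers $\mathcal E(z_0,0)$, $z_0\in Z$. Its measure is at most $\eta_1/2$. Choose $\delta_2>0$ such that $\mathcal E(z,v)\in G$ whenever $|z-z_0|+|v|\le\delta_2$ for some $z_0\in Z$. Finally, put
\[
\eta_2=\min\{\eta_1,\eta(\delta_2)\},\qquad\eps=\min\{\sqrt{\eta_2},\,c/2\}.
\]

\emph{Step 3.} Divide $J$ into consecutive intervals $J_m$ of length $1$ and a remainder of length less than $1$. Put $\kappa_m=\int_{J_m}|z'|^2$. We bound the number of indices with $\kappa_m>\eta_1$. Write $\mathcal E$ for $\mathcal E(z,z')$. Since $\nu\cdot z'=0$ and $a\ge3$,
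\[
\mathcal E'=-a|z'|^2+\zeta\cdot z'\le-2|z'|^2+\eps^2 .
\]
Let $\psi$ be a primitive of the characteristic function of $\RR\setminus G$. If $\kappa_m\le\eta_2$, then $\mathcal E$ stays in $G$ on $J_m$ by Step 1, so $\psi(\mathcal E)$ is constant there. If $\kappa_m>\eta_2$, then $\mathcal E$ drops by at least $\kappa_m$ between the ends of $J_m$. So $\psi(\mathcal E)$ never increases between the ends of an interval $J_m$, and it drops by at least $\eta_1/2$ when $\kappa_m>\eta_1$. As $|\mathcal E|\le E_0:=(1+b)\Lambda^2+\Lambda$, there are at most $4E_0/\eta_1$ such indices.

\emph{Step 4.} The union of the other intervals $J_m$ has at most $1+4E_0/\eta_1$ components. Let $J'$ be one of them. By Step 1 and (i), there is a single $z_0\in Z$ with $|z-z_0|+|z'|\le\delta$ on $J'$. If $z_0\ne0$, then some $\ell_i(z)$ is positive on $J'$ by (ii).

Suppose that $z_0=0$, and put $\phi=p\cdot z$, so that $|\phi|,|\phi'|\le\delta$ on $J'$. At almost every point, \eqref{tang} and \eqref{damped} give $z''+az'+bz=\Pi_L(p+\zeta)$, where $L=L(z)$. Hence
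\[
\phi''+a\phi'+b\phi=|\Pi_Lp|^2+\Pi_Lp\cdot\zeta .
\]
Where $\phi\ne0$ we have $\Pi_Lp\neq0$, because $z\in L$, and so the right side is at least $c^2/2$. By (iii), $\phi''\ge c^2/4$ a.e.\ on $\{\phi\ne0\}$. Moreover, $\phi''=0$ a.e.\ on $\{\phi=0\}$. Thus $\phi$ is convex on $J'$. Consequently $\{\phi=0\}$ has at most two components and $\{\phi\ne0\}$ has at most three. Each of the latter has length at most $8\delta/c^2\le1$, since $|\phi'|\le\delta$. So $J'$ is a union of at most five closed intervals of the required kinds.
\end{proof}

\begin{theorem}\label{scales}
Let $g$ be an analytic metric near $0\in\RR^n$ with $g(0)$ the identity, and let $K=\{\ell_1\ge0,\dots,\ell_k\ge0\}$, where not all $\ell_i$ vanish. Then there are $r>0$, $A\in\mathbb N$ and a finite set $\mathcal P$ of unit vectors with the following property. Let $x:[0,T]\to K\cap B(0,r)$ be a unit speed weak geodesic, and let $0<T'<T\le r$. Then $[T',T]$ is a union of at most $A$ intervals $[t_1,t_2]$, each of which satisfies one of the conditions
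\begin{itemize}
\item[(a)] $\log t_2-\log t_1\le1$;
\item[(b)] $\ell_i(x)>0$ on $[t_1,t_2]$ for some $i$;
\item[(c)] $p\cdot x=0$ on $[t_1,t_2]$ for some $p\in\mathcal P$.
\end{itemize}
\end{theorem}

\begin{proof}
Put $F=\bigcap_i\ker\ell_i$, $W=F^\perp$, $K'=K\cap W$ and $h=\Pi_Wx$. Then $\ell_i(x)=\ell_i(h)$ and $N_K(x)=N_{K'}(h)$, where the second normal cone is taken in $W$. Fix $r_0\le1$ such that $g$ is analytic near $\overline B(0,4r_0)$ and $\|g-g(0)\|\le1/2$ there. We take $r\le r_0$. The constants $C$ below depend only on $g$, $r_0$ and the forms $\ell_i$.

\emph{Step 1. Comparison with a geodesic of $F$.} Let $\bar x$ be the geodesic of $(F,g|_F)$ with initial position $\Pi_Fx(0)$ and initial velocity $\Pi_F\dot x(0)$. Its Euclidean speed is less than $3$, so it stays in $\overline B(0,4r_0)$ on $[0,T]$. By the geodesic equation of $F$, the vector
\[
\mu:=\Theta(\bar x,\dot{\bar x})-g(\bar x)\ddot{\bar x}
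\]
lies in $W$ and is an analytic function of $(\bar x,\dot{\bar x})$. If $F=\{0\}$, then $\bar x=0$ and $\mu=0$. Apply Lemma \ref{noether} to the geodesic vector field of $F$, and put $D=D_0+2$. Define
\[
c_0=h(0),\qquad c_1=\dot h(0),\qquad c_j=\mu_{j-2}\quad(2\le j\le D),
\]
\[
m(t)=\max_{0\le j\le D}|c_j|t^j,\qquad m_2(t)=\max_{2\le j\le D}|c_j|t^{j-2}.
\]
The function $m_2$ is nondecreasing. For $0<t\le T$ we have $m_2(t)\le m(t)/t^2$, $|c_0|+|c_1|\le2m(t)/t$, and
\begin{equation}\label{mu}
\Big|\mu(t)-\sum_{j=2}^Dc_jt^{j-2}\Big|\le Ct\,m_2(t).
\end{equation}

Put $y=x-\bar x$, so that $\Pi_Wy=h$, $y(0)=c_0$ and $\dot y(0)=c_1$. From \eqref{EL2},
\begin{equation}\label{y}
g(x)\ddot y=\mu+\nu+\omega,\qquad|\omega|\le C(|y|+|\dot y|).
\end{equation}
We have $\nu\cdot\ddot x=0$, and also $\nu\cdot\ddot{\bar x}=0$ because $\nu\in W$. Multiplying \eqref{y} by $\ddot y$ therefore eliminates $\nu$ and gives $|\ddot y|\le C(m_2+|y|+|\dot y|)$. By Gronwall's inequality,
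\[
|y|+|\dot y|\le C\big(|c_0|+|c_1|+t\,m_2(t)\big),\qquad|\ddot y|\le C\big(|c_0|+|c_1|+m_2(t)\big).
\]
It follows that
\begin{align}
|h(t)-c_0-c_1t|&\le C\big(t\,m(t)+t^2m_2(t)\big),\label{h1}\\
|h(t)|+t|\dot h(t)|+t^2|\ddot h(t)|&\le C\,m(t).\label{h2}
\end{align}
Now use $\|g(x)-g(0)\|\le Cr$, $t\le r$ and \eqref{mu} in \eqref{y}, and apply $\Pi_W$. We obtain
\begin{equation}\label{h3}
\Big|\ddot h(t)-\nu(t)-\sum_{j=2}^Dc_jt^{j-2}\Big|\le Cr\,\frac{m(t)}{t^2}.
\end{equation}

\emph{Step 2. The dominant term.} If all $c_j$ vanish, then $h\equiv0$ by \eqref{h2}, and (c) holds for every $p\in W$. Assume that this is not the case. Let $\theta\in(0,1)$, to be fixed below. For each $j$ with $c_j\ne0$, let $T_j$ be the set of $t\in[T',T]$ such that
\[
|c_i|t^i\le\theta|c_j|t^j\quad\text{for all } i\ne j .
\]
This set is a closed interval or is empty, and $m(t)=|c_j|t^j$ on it. If $t$ lies in no $T_j$, then the ratio of two nonzero terms $|c_i|t^i$ and $|c_j|t^j$, $i\neq j$, lies between $\theta$ and $1/\theta$. For each pair $i,j$ this confines $\log t$ to an interval of length at most $2\log(1/\theta)$. So these $t$ are covered by intervals of type (a) whose number is bounded in terms of $D$ and $\theta$. It remains to treat the intervals $T_j$.

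Let $j\le1$. By \eqref{h1}, $|h(t)-c_jt^j|\le C(r+\theta)|c_j|t^j$ on $T_j$. Since $\max_i|\ell_i|$ is a norm on $W$, there is $i$ with $|\ell_i(c_j)|\ge|c_j|/C$. If $r+\theta$ is small enough, then $\ell_i(h)$ has no zero on $T_j$. Thus $T_j$ is of type (b).

Let $j\ge2$. For $t\in T_j$ put $s=\log t$ and $z(s)=h(t)/(|c_j|t^j)\in K'$. By \eqref{h2}, $|z|$, $|z'|$ and $|z''|$ are bounded by a constant $\Lambda$ which does not depend on $r$, $\theta$ or $x$. By \eqref{h3},
\begin{equation}\label{z}
z''+(2j-1)z'+j(j-1)z=\frac{\ddot h}{|c_j|t^{j-2}}=\frac{c_j}{|c_j|}+\tilde\zeta+\tilde\nu,
\end{equation}
where $\tilde\nu\in N_{K'}(z)$ and $|\tilde\zeta|\le C(r+\theta)$.

For each unit vector $p\in W$, take constants $\eps(p)$ and $A(p)$ for which Lemma \ref{model} holds with this $\Lambda$ and with $(a,b)=(2j-1,j(j-1))$, for all $2\le j\le D$. Choose a finite set $\mathcal P$ of unit vectors of $W$ such that the balls $B(p,\eps(p)/2)$, $p\in\mathcal P$, cover the unit sphere of $W$. Now fix $\theta$ and $r$ so small that the argument for $j\le1$ applies and that $|\tilde\zeta|\le\eps(p)/2$ for all $p\in\mathcal P$. None of these choices depends on $x$. Then \eqref{z} has the form \eqref{damped} for some $p\in\mathcal P$. Since $p\cdot x=p\cdot h$, Lemma \ref{model} shows that $T_j$ is a union of at most $A(p)$ intervals of types (a), (b) and (c).
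\end{proof}

The last lemma turns information about scales into a bound on cardinality.

\begin{lemma}\label{count}
Let $E\subset\RR$ be finite and let $A\in\mathbb N$. Suppose that for each $t_*\in E$ the set $\{\log|t-t_*|:t\in E,\ t\neq t_*\}$ can be covered by $A$ intervals of length $1$. Then $\#E\le8^A$.
\end{lemma}

\begin{proof}
Suppose that $\#E>8^A$, and put $E_0=E$. Given $E_i$, divide its convex hull into eight equal closed intervals. Let $E_{i+1}$ be the part of $E_i$ in an interval which contains the most points of $E_i$. Then $E_0,\dots,E_A$ all have at least two points, and their diameters satisfy $d_{i+1}\le d_i/8$. Take $t_*\in E_A$. Each $E_i$ contains a point $t_i$ with $d_i/2\le|t_i-t_*|\le d_i$. The $A+1$ numbers $\log|t_i-t_*|$ are at mutual distances at least $\log4>1$, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
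\section{Switch points and subanalyticity of the intrinsic distance}\label{sec4}

We first prove the uniform bound. The geodesics in it need not be minimizing.

\begin{theorem}\label{main1}
Let $S$ be a locally polyhedral subset of a real analytic Riemannian manifold, and let $\Sigma\subset S$ be compact. There is a constant $N$ such that every weak geodesic on $S$ which lies in $\Sigma$ and has length $l$ has at most $N(1+l)$ switch times. Between consecutive switch times it is a geodesic of a stratum.
\end{theorem}

\begin{proof}
We first prove a local statement. Let $g$ be an analytic metric near $0\in\RR^n$ with $g(0)$ the identity, and let $K$ be defined by $k$ linear forms. We claim that there are $r>0$ and $N_0$ such that every unit speed weak geodesic in $K\cap B(0,r)$ of length at most $r$ has at most $N_0$ switch times.

We argue by induction on $n+k$. If all the forms vanish, in particular if $n=0$ or $k=0$, there are no switch times. Otherwise take $r$, $A$ and $\mathcal P$ from Theorem \ref{scales}. The inductive hypothesis applies to the $k$ cones obtained by omitting one form, and to the restrictions of the data to the hyperplanes $p^\perp$, $p\in\mathcal P$. These are finitely many systems. After decreasing $r$, the claim holds for all of them with this $r$ and a common bound $N'$.

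Let $x$ be a weak geodesic as in the claim, let $E$ be a finite set of its switch times, and let $t_*\in E$. If $E$ has points to the right of $t_*$, apply Theorem \ref{scales} to $t\mapsto x(t_*+t)$, with $T'$ smaller than all the gaps of $E$. By (R1) and (R2), an interval of type (b) or (c) has at most $N'$ switch times in its interior, hence at most $N'+2$ in all. So the numbers $\log(t-t_*)$, with $t\in E$ and $t>t_*$, are covered by $A(N'+2)$ intervals of length $1$. The same holds to the left of $t_*$, because the reversed curve is also a weak geodesic. By Lemma \ref{count},
\[
\#E\le N_0:=8^{2A(N'+2)}.
\]
Since $E$ was an arbitrary finite set of switch times, the claim follows.

Now cover $\Sigma$ by finitely many of these coordinate balls. There is $\tau>0$, smaller than all their radii, such that every curve in $\Sigma$ of length at most $\tau$ lies in one of them. A nonconstant weak geodesic has constant speed, so it can be given unit speed and cut into at most $1+l/\tau$ such pieces. This proves the bound. The last assertion was observed after (R2).
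\end{proof}

\begin{theorem}\label{main2}
Let $S$ be a connected locally polyhedral subset of a real analytic Riemannian manifold $M$. Suppose that $S$ is compact or that $M$ is complete. Then the intrinsic distance $d^S:S\times S\to\RR$ is subanalytic.
\end{theorem}

\begin{proof}
Since $S$ is connected and is convex in charts, $d^S$ is finite and continuous. Let $\Sigma_0\subset S$ be compact. By the Arzel\`a--Ascoli theorem, any two points of $\Sigma_0$ are joined by a shortest path in $S$. These paths have bounded length and lie in a compact set $\Sigma\subset S$.

Cover $\Sigma$ by the interiors of finitely many closed coordinate balls $B_\alpha$, in charts where $S$ is a cone $K_\alpha$. For each $\alpha$ and each of the finitely many subspaces $L=L(x)$, $x\in K_\alpha$, let $\exp^L$ be the exponential map of $g|_L$. Choose $\tau>0$ such that every curve in $\Sigma$ of length at most $\tau$ lies in some $B_\alpha$, and such that each $\exp^L$ is defined and analytic near the compact set
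\[
\{(x,v)\in L\times L:x\in B_\alpha,\ \|v\|_x\le\tau\}.
\]
Let $E_{\alpha,L}$ consist of the pairs in this set for which $\exp^L_x(tv)\in K_\alpha$ for all $t\in[0,1]$. Let $\mathcal R\subset M\times M\times\RR$ be the union of the images of the sets $E_{\alpha,L}$ under the maps
\[
(x,v)\mapsto\big(x,\exp_x^Lv,\|v\|_x\big).
\]
Then $\mathcal R$ is compact and subanalytic. If $(x,y,l)\in\mathcal R$, then $x$ and $y$ are joined in $S$ by a curve of length $l$. Also, $(x,x,0)\in\mathcal R$ for $x\in\Sigma$.

Cut a unit speed shortest path between points of $\Sigma_0$ at its switch times and at the multiples of $\tau$. By Proposition \ref{short} and Theorem \ref{main1}, the number of pieces is at most some $N_1$ which depends only on $\Sigma_0$, and each piece gives an element of $\mathcal R$. Hence, for $x,y\in\Sigma_0$,
\[
d^S(x,y)=\min\Big\{\sum_{i=1}^{N_1}l_i:\ (x_{i-1},x_i,l_i)\in\mathcal R,\ x_0=x,\ x_{N_1}=y\Big\}.
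\]
The right side is a subanalytic function. Since subanalyticity is a local property and $\Sigma_0$ is arbitrary, the theorem follows.
\end{proof}

\begin{corollary}
Let $S$ be compact, connected and locally polyhedral, and let $x\in S$. The cut locus of $x$, that is, the closure of the set of points joined to $x$ by more than one shortest path in $S$, is subanalytic. In particular, it is homeomorphic to a finite simplicial complex.
\end{corollary}

\begin{proof}
A point $y$ is joined to $x$ by two shortest paths if and only if there are $z\ne z'$ in $S$ with $d^S(x,z)=d^S(x,z')$ and
\[
d^S(z,y)=d^S(z',y)=d^S(x,y)-d^S(x,z).
\]
The assertion follows from Theorem \ref{main2} and (F1).
\end{proof}

We turn to the counterexamples. They rest on the fact that the distance function determines the Jacobi fields along a geodesic, and these need not be subanalytic where the geodesic ends at a singular point. On the half-space $\{x_1>0\}$ of Euclidean $\RR^3$ we use the coordinates $(s,\rho,y)$ given by
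\[
(x_1,x_2,x_3)=\big((1+\rho)\cos s,\ (1+\rho)\sin s,\ y\big),\qquad |s|<\pi/2,\quad \rho>-1,
\]
and we put $u=\tan s$. The chart $(u,\rho,y)$ is analytic and semialgebraic.

\begin{lemma}\label{jacobi}
Let $0<s_0<\pi/2$ and let $q$ be smooth and positive on $(0,s_0]$. Let $S$ be a compact subset of $\{0\le s\le s_0,\ \rho\ge0\}$ on which $2\rho\ge q(s)y^2$ whenever $s>0$. Suppose that $S$ contains the points $X(s,\eta)=(s,f(s,\eta),\eta)$ for $(s,\eta)$ in a neighborhood of $(0,s_0]\times\{0\}$ in $(0,s_0]\times\RR$, where $f$ is smooth and $f(s,\eta)=\frac12q(s)\eta^2+O(\eta^4)$. Put $o=X(s_0,0)$. Then, for $0<s<s_0$,
\begin{equation}\label{limit}
\lim_{\eta\to0}\frac{d^S(X(s,\eta),o)-(s_0-s)}{\eta^2}=\frac12R(s),
\end{equation}
where
\[
R(s)=\min\Big\{\int_s^{s_0}\big(Y'^2+qY^2\big):\ Y\in H^1(s,s_0),\ Y(s)=1,\ Y(s_0)=0\Big\}.
\]
\end{lemma}

\begin{proof}
Let $Y$ be the minimizer, which is smooth. For small $\eta$ the curve $\sigma\mapsto X(\sigma,\eta Y(\sigma))$, $s\le\sigma\le s_0$, joins $X(s,\eta)$ to $o$ in $S$. Its squared speed is $1+\eta^2(Y'^2+qY^2)+O(\eta^4)$. This proves the upper bound in \eqref{limit}.

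For the lower bound, let $(\sigma(t),\rho(t),y(t))$, $0\le t\le l$, be a unit speed shortest path from $X(s,\eta)$ to $o$. From $(1+\rho)^2\dot\sigma^2+\dot y^2\le1$ we get $(1+\rho)\dot\sigma\le1-\dot y^2/2$, that is,
\begin{equation}\label{defect}
1-\dot\sigma\ge\frac{2\rho+\dot y^2}{2(1+\rho)}\ge0 .
\end{equation}
The integral of the left side is $l-(s_0-s)$, which tends to $0$ with $\eta$ by the upper bound. Hence $\sigma(t)-s-t\to0$ uniformly. Also $\int\rho\to0$, and since $\rho$ is $1$-Lipschitz, $\rho\to0$ uniformly.

Let $Y_\eta$ be the function $y/\eta$, transferred to $[s,s_0]$ by the increasing affine change of variable. It is admissible in the definition of $R(s)$. Integrate \eqref{defect}, and use $2\rho\ge q(\sigma)y^2$ together with the continuity and positivity of $q$. We get
\[
l-(s_0-s)\ge(1-o(1))\frac{\eta^2}2\int_s^{s_0}\big(Y_\eta'^2+qY_\eta^2\big)\ge(1-o(1))\frac{\eta^2}{2}R(s).\qedhere
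\]
\end{proof}

\begin{theorem}\label{main3}
There are compact connected semialgebraic prox-regular sets $S_1,S_2\subset\RR^3$, each locally polyhedral at all points but one, and points $o_i\in S_i$, with the following properties.
\begin{itemize}
\item[(a)] Near its exceptional point, $S_1$ is a convex circular cone in an analytic chart. The function $d^{S_1}(\cdot,o_1)$ is not subanalytic.
\item[(b)] The function $d^{S_2}(\cdot,o_2)$ is not definable in $\Ranexp$.
\end{itemize}
In particular, Hardt's conjecture is false.
\end{theorem}

\begin{proof}
In both examples the point $X(s,\eta)$ of Lemma \ref{jacobi} depends semialgebraically on $(u,\eta)$. So if $d^S(\cdot,o)$ is definable in $\Ran$ or in $\Ranexp$, then by \eqref{limit} so is $R$, as a function of $u$.

(a) Let
\[
S_1=\{0\le u\le1,\ 0\le\rho\le1,\ y^2\le2u\rho\}.
\]
In the chart $(u,\rho,y)$ this is a convex circular cone truncated by two planes. It is therefore prox-regular. The three bounding surfaces meet transversally, so $S_1$ is a manifold with corners away from the vertex. Lemma \ref{jacobi} applies with $s_0=\pi/4$, $q=1/u=\cot s$ and $f=q\eta^2/2$.

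Testing with an affine function $Y$ gives $R(s)=O(\log(1/s))$ as $s\to0$. On the other hand, suppose that $R(s)\le R_0$. The minimizer satisfies $|Y(\sigma)-1|^2\le R_0(\sigma-s)$, so $Y\ge1/2$ on $[s,s+1/(4R_0)]$. Then
\[
R_0\ge\frac14\int_s^{s+1/(4R_0)}\cot\sigma\,d\sigma,
\]
which fails for small $s$. Thus $R$ tends to infinity as $u\to0$, but more slowly than any power of $1/u$. By (F2), $R$ is not definable in $\Ran$. Since the graph of $d^{S_1}(\cdot,o_1)$ is bounded, it is not subanalytic.

(b) Put
\[
Y_0(s)=\cos s\,\exp\big(\tfrac12\cot s\big),\qquad w=\frac{Y_0'}{Y_0}=-u-\frac{1+u^2}{2u^2},\qquad q=\frac{Y_0''}{Y_0}=w'+w^2,
\]
where the derivatives are taken in $s$. Then $q$ is a rational function of $u$, and $s^4q$ is analytic near $s=0$ with value $1/4$ there. Fix $s_0\in(0,\pi/2)$ such that $q>0$ on $(0,s_0]$, and put $u_0=\tan s_0$. Let $S_2$ consist of the point $s=\rho=y=0$ and the set
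\[
\{0<s\le s_0,\ \ q(s)y^2+\rho^2/u^2\le2\rho\}.
\]
Its slice at $s$ is the filled ellipse $(\rho-\alpha)^2/\alpha^2+y^2/\beta^2\le1$, where $\alpha=u^2$ and $\beta=u/\sqrt q$. The functions $\alpha/s^2$ and $\beta/s^3$ are analytic and positive on $[0,s_0]$. So $S_2$ is compact, connected and semialgebraic, and it is a manifold with corners away from its tip.

We check prox-regularity in the coordinates $(s,\rho,y)$. The support function of the slice, in a unit direction $(\omega_1,\omega_2)$, is
\[
H(s)=\alpha\omega_1+|v(s)|,\qquad v=(\alpha\omega_1,\beta\omega_2).
\]
Uniformly in the direction, we have $|v|\le Cs^2$, $|v'|\le C|v|/s$ and $|v''|\le C$. Hence $H''\le C+|v'|^2/|v|\le C$ on $(0,s_0]$. It follows that for $X_1,X_2\in S_2$ and $0<\lambda<1$, the point $X_1+\lambda(X_2-X_1)$ lies within $C\lambda|X_2-X_1|^2$ of a point $Z_\lambda\in S_2$ with the same coordinate $s$. If $\nu$ is a proximal normal at $X_1$, then $\nu\cdot(Z_\lambda-X_1)\le O(\lambda^2)$. Dividing by $\lambda$ and letting $\lambda\to0$, we get
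\[
\nu\cdot(X_2-X_1)\le C|\nu|\,|X_2-X_1|^2 .
\]
Thus $S_2$ is prox-regular.

Lemma \ref{jacobi} applies with $f=\alpha\big(1-\sqrt{1-\eta^2/\beta^2}\big)$, since $\alpha/\beta^2=q$. The minimizer $Y$ solves $Y''=qY$ and vanishes at $s_0$. So it is a multiple of $Y_0(\sigma)\int_\sigma^{s_0}Y_0^{-2}$, and integration by parts gives
\[
R(s)=-Y'(s)=-w+\Big(Y_0(s)^2\int_s^{s_0}Y_0^{-2}\Big)^{-1}.
\]
Substituting $\xi=\tan\sigma$ in the integral, we obtain
\[
\frac{1+u^2}{R+w}=e^{1/u}\int_u^{u_0}e^{-1/\xi}\,d\xi .
\]
If $R$ were definable in $\Ranexp$, then so would be the function
\[
e^{1/u}\int_0^ue^{-1/\xi}\,d\xi=e^{1/u}\int_0^{u_0}e^{-1/\xi}\,d\xi-\frac{1+u^2}{R+w}.
\]
By repeated integration by parts, this function has the asymptotic expansion $\sum_{m\ge1}(-1)^{m-1}m!\,u^{m+1}$ as $u\to0^+$. The series diverges for all $u\neq0$, which contradicts (F3).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
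\begin{thebibliography}{99}

\bibitem{AB} F. Albrecht and I. D. Berg, \emph{Geodesics in Euclidean space with analytic obstacle}, Proc. Amer. Math. Soc. 113 (1991), 201--207.

\bibitem{ABB} S. B. Alexander, I. D. Berg and R. L. Bishop, \emph{The Riemannian obstacle problem}, Illinois J. Math. 31 (1987), 167--184.

\bibitem{BL} A. Bernig and A. Lytchak, \emph{Tangent spaces and Gromov--Hausdorff limits of subanalytic spaces}, J. Reine Angew. Math. 608 (2007), 1--15.

\bibitem{BM} E. Bierstone and P. D. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. Inst. Hautes \'Etudes Sci. 67 (1988), 5--42.

\bibitem{Buchner} M. A. Buchner, \emph{Simplicial structure of the real analytic cut locus}, Proc. Amer. Math. Soc. 64 (1977), 118--121.

\bibitem{Canino} A. Canino, \emph{On $p$-convex sets and geodesics}, J. Differential Equations 75 (1988), 118--157.

\bibitem{DMM} L. van den Dries, A. Macintyre and D. Marker, \emph{Logarithmic-exponential power series}, J. London Math. Soc. (2) 56 (1997), 417--434.

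\bibitem{DM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996), 497--540.

\bibitem{Federer} H. Federer, \emph{Curvature measures}, Trans. Amer. Math. Soc. 93 (1959), 418--491.

\bibitem{FPR} J. Ferrera, M. R. Pouryayevali and H. Radmanesh, \emph{Weak geodesics on prox-regular subsets of Riemannian manifolds}, arXiv preprint, May 2022.

\bibitem{GG} V. Grandjean and D. Grieser, \emph{The exponential map at a cuspidal singularity}, J. Reine Angew. Math. 736 (2018), 33--67.

\bibitem{Hardt} R. M. Hardt, \emph{Some analytic bounds for subanalytic sets}, in: Differential Geometric Control Theory, Progr. Math. 27, Birkh\"auser, Boston, 1983, 259--267.

\bibitem{KO} K. Kurdyka and P. Orro, \emph{Distance g\'eod\'esique sur un sous-analytique}, Rev. Mat. Univ. Complut. Madrid 10 (1997), 173--182.

\bibitem{MS} A. Marino and D. Scolozzi, \emph{Geodetiche con ostacolo}, Boll. Un. Mat. Ital. B (6) 2 (1983), 1--31.

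\bibitem{Sussmann} H. J. Sussmann, \emph{A bang-bang theorem with bounds on the number of switchings}, SIAM J. Control Optim. 17 (1979), 629--651.

\bibitem{Tamm} M. Tamm, \emph{Subanalytic sets in the calculus of variation}, Acta Math. 146 (1981), 167--199.

\bibitem{Weiss} G. S. Weiss, \emph{A homogeneity improvement approach to the obstacle problem}, Invent. Math. 138 (1999), 23--50.

\bibitem{Yang} C. Yang, \emph{Geodesics in 3-dimensional Euclidean space with one or two analytic obstacles}, arXiv preprint.

\end{thebibliography}

\end{document}
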